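# Strong Mal'cev Conditions for Difference Terms and Weak Difference Terms

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that having a weak difference term is a strong Mal'cev condition, and that the same is true of having a difference term. No finiteness assumption is made. It follows that one finite system of linear identities is the weakest idempotent Mal'cev condition that forces abelian algebras to be affine. We also show that a finite idempotent system of linear identities has this effect exactly when it has no solution in real convex combinations. The proofs combine the linear commutator with the relative property (T) of Kazhdan and Margulis.

## 1 Introduction

A term $d(x,y,z)$ is a weak difference term for a variety if
$$d(b,b,a)\;[\theta,\theta]\;a\;[\theta,\theta]\;d(a,b,b)$$
whenever $(a,b)$ belongs to a congruence $\theta$ of one of its members. It is a difference term if, in addition, $d(x,x,y)\approx y$. These terms carry much of commutator theory beyond congruence modularity (see [3], [9], [18]). Weak difference terms exist in all congruence meet semidistributive varieties, all locally finite Taylor varieties, and all varieties with a nontrivial congruence lattice identity.

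Kearnes and Szendrei [4] showed that the linear and symmetric commutators agree in every variety with a Taylor term. Using this and Lipparini's work [10], they proved that each kind of term is characterized by an idempotent Mal'cev condition. They also identified the condition for a weak difference term as the weakest idempotent one under which abelian algebras are affine. Their conditions, like the later ones in [5] and [6], are infinite disjunctions of longer and longer systems of identities.

A Mal'cev condition is *strong* if it consists of a single finite system. Siggers [16] found one that characterizes Taylor varieties among the locally finite varieties, and Olšák [13] found one that characterizes all Taylor varieties. Several other classical classes have no such description, even in the locally finite case [7]. The identities of Siggers and Olšák hold in convex sets, which have no weak difference term, so they do not characterize either of the classes considered here.

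We show that both disjunctions of Kearnes and Szendrei can be replaced by single systems. A variety has a weak difference term if and only if it has an idempotent term $t$ satisfying $13000$ identities
$$t(u_{e1},\dots,u_{en})\approx t(v_{e1},\dots,v_{en}),\qquad u_{ei},v_{ei}\in\{x,y\},$$
such that, in each argument place, $y$ occurs more often on the left than on the right (Theorem 5.2). The arity can be fixed in advance. There is a similar strong condition for difference terms (Theorem 5.3). We also obtain a linear programming test for whether a system of linear identities implies a weak difference term (Corollary 5.4).

The linear commutator supplies identities of the displayed kind, and the difficulty is to bound their number. We pass to a high power of $t$, whose variables are indexed by words. Any number of identities of $t$ can be merged into one identity of the power, which has the required surplus of $y$'s on most words. Idempotence yields further identities, one for each order preserving change of the positions in a word. Olšák exploits the simplest of these, the shift, in [14]. We take the positions from an orderable group with relative property (T). This makes it possible to spread the surplus over all words with a bounded number of identities. For difference terms an exact count is needed in place of a surplus, and we obtain it by a rounding argument based on Krieger's marker lemma.

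## 2 Balances and Matrices

We allow any finite set $I$ to index the variables of a term $s$. For $U\subseteq I$, let $s[U]$ be the binary term obtained by putting $y$ in the places from $U$ and $x$ in all other places.

**Definition 2.1** An **equation** of $s$ is a pair $(U,V)$ for which $s[U]\approx s[V]$ holds. Its **balance** is the function $1_U-1_V$ on $I$.

- A variety satisfies $\Lambda_k$ if it has an idempotent term with $k$ equations whose balances have a strictly positive sum.
- It satisfies $\Lambda_k^*$ if it has an idempotent term $t$ and sets $Z\subseteq W$ of variables such that $t[Z]\approx y$ and $1_W$ is a sum of $k$ balances.

Both conditions become weaker as $k$ grows, since $(\emptyset,\emptyset)$ is an equation. For fixed $k$ they are strong Mal'cev conditions. Indeed, we may identify variables that belong to exactly the same sets among those named, and add fictitious variables for the permitted membership patterns that do not occur. The term then has one variable for each permitted pattern, and the identities are completely specified.

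A **Taylor term** is an idempotent term in which each variable lies in $U\setminus V$ for some equation $(U,V)$. Such a term exists exactly when the variety satisfies a nontrivial idempotent Mal'cev condition ([17]; see [4, Lemma 4.3]). A term witnessing $\Lambda_k$ is a Taylor term.

From now until Section 5, $\mathcal V$ is an idempotent variety and $\mathbf F$ is its free algebra on $x,y$. A term $t$ **refines** $s$ if $s$ is obtained from $t$ by identifying variables. Sets of variables of $s$ pull back to $t$, and we keep their names. Pulling back preserves $s[U]$, equations and balances. By idempotence, the term
$$s*s'=s\big(s'(x_{ii'}:i'\in I'):i\in I\big)$$
refines both $s$ and $s'$. We write $t^{*L}$ for $t*\cdots*t$ with $L$ factors.

Let $\mathcal M$ be the set of $1,1$-matrices of $\mathbf F$. This is the subuniverse of $\mathbf F^4$ generated by all matrices with two equal rows or two equal columns. The **alternating sum** of $\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ is $a-b-c+d$, formed in the free abelian group $\mathbb ZF$. For $\omega\in\mathbb ZF$, let $\|\omega\|$ be the least number of matrices in $\mathcal M$ whose alternating sums add up to $\omega$, or $\infty$ if there are none. This function is subadditive, and interchanging columns shows that $\|-\omega\|=\|\omega\|$. By [4, Lemma 2.6 (5)], $\|a-b\|$ is finite exactly when $(a,b)$ lies in the linear commutator $[1,1]_\ell$.

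**LEMMA 2.2** *Let $s$ be a term with variables $I$. Suppose that $a_{ij},b_{ij}\in F$ and $\|\sum_{j=1}^k(a_{ij}-b_{ij})\|\le k$ for every $i\in I$. Put $a_j=s(a_{ij}:i\in I)$ and $b_j=s(b_{ij}:i\in I)$. Then $\|\sum_j(a_j-b_j)\|\le 10k^2$.*

**Proof:** Suppose first that all the given sums are zero. Then each list $(b_{ij})_j$ is a rearrangement of $(a_{ij})_j$. There is a fixed sequence of at most $k^2$ transpositions, as in bubble sort, such that every rearrangement is effected by a subsequence. Run through this sequence for all $i$ at once, performing or skipping each step as $i$ requires.

At a given step, two entries $a,b$ of a list become $a',b'$. The matrix $\left[\begin{smallmatrix}a&a'\\b'&b\end{smallmatrix}\right]$ is in $\mathcal M$ whether the step is performed or skipped. Applying $s$ to these matrices shows that the sum of the resulting list changes by one alternating sum at each step. This gives the bound $k^2$.

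In general, express each given sum with exactly $k$ matrices, padding with constant ones. Append their off-diagonal entries to the first list and their diagonal entries to the second. The new lists have length $3k$ and equal sums, and $s$ turns the appended entries into the entries of $k$ matrices. The bound is now $9k^2+k$. $\square$

**LEMMA 2.3** *If $\|s[W]-x\|\le k$, then $1_W$ is a sum of $2k+1$ balances of some refinement of $s$.*

**Proof:** By idempotence, $\mathbf F^2$ is generated by $\{x,y\}^2$. Hence $\mathcal M$ is generated by those of its generators whose entries lie in $\{x,y\}$. The entries of any matrix in $\mathcal M$ can therefore be written as $s'[W_1],\dots,s'[W_4]$, for some term $s'$, with
$$1_{W_1}-1_{W_2}-1_{W_3}+1_{W_4}=0.$$
Let $t$ refine $s$ and the terms arising in this way from $k$ matrices for $s[W]-x$. In $\mathbb ZF$ we have
$$t[W]-t[\emptyset]-\sum_{j=1}^k\big(t[W_{j1}]-t[W_{j2}]-t[W_{j3}]+t[W_{j4}]\big)=0.$$
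The $2k+1$ positive summands can be matched with equal negative summands. The matched pairs are equations of $t$, and their balances add up to $1_W$. $\square$

Let $N_0$ be the equality relation on $F$. Let $N_{r+1}$ be the set of bottom rows of matrices in $\mathcal M$ whose top row lies in $N_r\circ N_r$. Each $N_r$ is a tolerance, and $N_r\circ N_r\subseteq N_{r+1}$. Their union is a congruence modulo which $1$ centralizes $1$, so it contains $[1,1]$. Induction on $r$ shows that $\|a-b\|$ is finite for $(a,b)\in N_r$. For $r=1$ it is at most $1$.

A **translation** of a term is a unary polynomial of $\mathbf F$ obtained by fixing all but one of its variables. The next proof adapts the substitution used in [4, Lemma 4.4].

**LEMMA 2.4** *Suppose that $\mathcal V$ has a Taylor term, and let $r$ be given. Every term has a refinement $t$ such that $\|\tau(a)-\tau(b)\|\le2$ for all $(a,b)\in N_r$ and all translations $\tau$ of $t$.*

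**Proof:** Let $f$ be a Taylor term and write $N=N_1$. A $j$-translation will mean a translation of $f$ in its $j$-th variable. We make two observations, valid for each $j$.

(i) *If $a\,N\,b\,N\,c$, then some $j$-translation maps $(a,c)$ into $N$.* A Taylor identity gives $f(\bar p)=f(\bar q)$, with all arguments in $\{b,c\}$, $p_j=c$ and $q_j=b$. Let $\tau$ have the parameters $\bar p$. Then $\tau(a)\;N\;f(\bar q)=\tau(c)$.

(ii) *If $\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]\in\mathcal M$ and $a\,N\,b$, then some $j$-translation maps $(c,d)$ into $N$.* Choose $e$ with $\left[\begin{smallmatrix}a&b\\e&e\end{smallmatrix}\right]\in\mathcal M$. A Taylor identity gives $f(\bar p)=f(\bar q)$, with all arguments in $\{a,b\}$, $p_j=a$ and $q_j=b$. Apply $f$ to the given matrix in place $j$ and to $\left[\begin{smallmatrix}p_l&q_l\\e&e\end{smallmatrix}\right]\in\mathcal M$ in each other place $l$. The top entries of the result are equal. Its bottom row is $(\tau(c),\tau(d))$, where all parameters of $\tau$ equal $e$.

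We claim that for each $r$ there is an $L$ with the following property. For any pair in $N_r$ and any sequence $j_1,\dots,j_L$, the pair can be taken into $N$ by applying suitable $j_1,\dots,j_L$-translations in turn.

For $r=0$ take $L=0$. Suppose that $L$ works for $r$, and consider $\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]\in\mathcal M$ with $a\,N_r\,a'\,N_r\,b$. We apply translations to all five elements; this preserves $\mathcal M$, $N_r$ and $N$. The first $L$ take $(a,a')$ into $N$, and the next $L$ do the same for $(a',b)$. We finish with (i) and (ii). Thus $2L+2$ works for $r+1$.

Put $g=f^{*L}$, taking $L\ge1$. By idempotence, the claim says that for $(a,b)\in N_r$ and each variable of $g$, some translation $\tau_0$ in that variable maps $(a,b)$ into $N$. If $\tau$ is any translation of $g$ in the same variable, then $(\tau_0(a),\tau_0(b))$ and $(\tau(a),\tau(b))$ are the rows of a matrix in $\mathcal M$. Hence $\|\tau(a)-\tau(b)\|\le2$.

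Finally, given a term $s$, take $t=g*s$. A translation of $t$ is a translation of $s$, which preserves $N_r$, followed by a translation of $g$. $\square$

## 3 Bounding the Number of Equations

Fix a term $t$ with variables $I=\{0,\dots,n-1\}$. If $P$ is a linearly ordered set of **positions**, a **word** is an element of $I^P$. A function on words is **local** if it depends on finitely many positions.

Suppose that $\varphi:I^P\to F$ depends only on $p_1<\dots<p_L$. Regard it as a function on $I^L$, and define its **value** to be $t^{*L}(\varphi(v):v\in I^L)$. The first position corresponds to the outermost occurrence of $t$. By idempotence, inserting a position on which $\varphi$ does not depend leaves the value unchanged. This has the following consequence.

> If $g$ is an order automorphism of $P$, acting on words by $(gw)(p)=w(g^{-1}p)$, then $\varphi$ and $\varphi\circ g$ have the same value. $\quad(3.1)$

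Let $\Gamma$ be the semidirect product of $\mathbb Z^2$ with a free group of rank two, whose generators act by
$$A=\begin{bmatrix}1&2\\0&1\end{bmatrix},\qquad B=\begin{bmatrix}1&0\\2&1\end{bmatrix}.$$
Let $S$ consist of these two generators and the two standard generators of $\mathbb Z^2$.

Free groups are orderable. Call an element of $\Gamma$ positive if its image in the free group is positive, or if it lies in $\mathbb Z^2$ and is lexicographically positive. Defining $p<q$ when $p^{-1}q$ is positive gives a linear order on $\Gamma$ that is preserved by left multiplication.

In this section $P=\Gamma$. Write $w_j$ for the letter of $w$ in position $(j,0)\in\mathbb Z^2$. Let $T=(-1,0)$, so that $(Tw)_j=w_{j+1}$.

The next lemma is the relative property (T) used by Margulis [11]. We include the standard proof, which follows Burger [1] and Shalom [15], in order to have a constant.

**LEMMA 3.1** *For every unitary representation $\pi$ of $\Gamma$, every vector $\xi$, and every $h\in\mathbb Z^2$,*
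$$\|\pi(h)\xi-\xi\|\le18\max_{s\in S}\|\pi(s)\xi-\xi\|.$$

**Proof:** The space of $\mathbb Z^2$-fixed vectors is $\Gamma$-invariant. We may therefore assume that $\xi$ is a unit vector orthogonal to it. It is enough to prove that the maximum $\delta$ on the right exceeds $1/9$.

Let $\rho$ be the spectral measure of $\xi$ on the dual group $(-\frac12,\frac12]^2$ of $\mathbb Z^2$. It is a probability measure with $\rho(\{0\})=0$, and
$$\int|e^{2\pi i\theta_j}-1|^2\,d\rho\le\delta^2\qquad(j=1,2).$$
Hence the square $Q=(-\frac16,\frac16)^2$ has measure at least $1-2\delta^2$. The set $\{A^{\pm1},B^{\pm1}\}$ is closed under transposition. So each of its members changes the measure of any Borel set by at most $2\delta$.

Split $Q\setminus\{0\}$ into the set $Q_1$ where $-1\le\theta_1/\theta_2<1$ and its complement $Q_2$. The sets $AQ_1$, $A^{-1}Q_1$, $BQ_2$, $B^{-1}Q_2$ lie in $(-\frac12,\frac12)^2$. On them $\theta_1/\theta_2$ belongs to $[1,3)$, $[-3,-1)$, $[\frac13,1)$, $[-1,-\frac13)$ respectively, so they are disjoint. Thus $1\ge2(1-2\delta^2)-8\delta$, which forces $\delta>1/9$. $\square$

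**LEMMA 3.2** *Let $b$ be a local real function on $I^\Gamma$ with $|b|\le1$, and let $M\ge1$ and $\varepsilon>0$. There are local real functions $\varphi_s$ $(s\in S)$, with $|\varphi_s|\le324$, such that*
$$\Big|\,b-\frac1M\sum_{j=0}^{M-1}b\circ T^j-\sum_{s\in S}(\varphi_s-\varphi_s\circ s)\Big|<\varepsilon .$$

**Proof:** We first show that every finite signed Borel measure $\mu$ on the compact space $I^\Gamma$ satisfies
$$\|\mu-h\mu\|_1\le324\max_{s\in S}\|\mu-s\mu\|_1\qquad(h\in\mathbb Z^2),\tag{3.2}$$
where $\|\cdot\|_1$ is the total variation norm.

Choose a finite measure $\nu$ with respect to which every $g\mu$ has a density. Let $\xi_g\in L^2(I^\Gamma\times\mathbb R)$ be the characteristic function of the region between $0$ and the density of $g\mu$. Here we use the product of $\nu$ and Lebesgue measure. Then
$$\|\xi_g\|^2=\|\mu\|_1,\qquad\|\xi_g-\xi_{g'}\|^2=\|g\mu-g'\mu\|_1 .$$
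The inner products of these vectors are therefore unchanged when the subscripts are multiplied on the left by an element of $\Gamma$. So $\Gamma$ acts unitarily on their closed span, and (3.2) is the square of the inequality in Lemma 3.1.

Let $D$ be the convex set of all functions $\sum_s(\varphi_s-\varphi_s\circ s)$ with $\varphi_s$ local and $|\varphi_s|\le324$. Local functions are dense among the continuous ones. If $b-b\circ T^j$ were outside the uniform closure of $D$, the Hahn–Banach theorem would give a signed measure $\mu$ with
$$\|\mu-T^j\mu\|_1\ \ge\ \int(b-b\circ T^j)\,d\mu\ >\ 324\sum_{s\in S}\|\mu-s\mu\|_1 .$$
This contradicts (3.2). Averaging over $j$ completes the proof. $\square$

We now merge an arbitrary number of equations into one.

**LEMMA 3.3** *Suppose that a sum of balances of $t$ is strictly positive on a nonempty set $W\subseteq I$, and let $\eta>0$. There are $L$, $M_0$, and an equation of $t^{*L}$ whose balance $\gamma$, evaluated at $(w_1,\dots,w_L)$, has the following property. For every word $w$ and every $M\ge M_0$, at most $\eta M$ of the integers $0\le j<M$ satisfy*
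$$w_{j+1},\dots,w_{j+L}\in W\quad\text{and}\quad\gamma(T^jw)\ne1 .$$

**Proof:** Let the given equations be $(U_e,V_e)$, $1\le e\le m$. Consider the list of $2m$ pairs of functions
$$(1_{U_e},1_{V_e}),\qquad(-1_{V_e},-1_{U_e}).$$
If $(c,c')$ is chosen uniformly from this list, then both $c(i)$ and $-c'(i)$ have positive expectation for each $i\in W$. Fix a normal sequence $(c_l,c'_l)_{l\ge1}$ from the list, meaning that every finite block occurs with its expected frequency. Put
$$\Sigma(w)=\sum_{l=1}^Lc_l(w_l),\qquad\Sigma'(w)=\sum_{l=1}^Lc'_l(w_l).$$

For any $\lambda:\mathbb Z\to\{x,y\}$, the functions $\lambda\circ\Sigma$ and $\lambda\circ\Sigma'$ have the same value. We prove this by induction on $L$, for arbitrary sequences from the list. For $z\in\mathbb Z$, the induction hypothesis says that
$$\lambda\Big(z+\sum_{l\ge2}c_l(w_l)\Big)\quad\text{and}\quad\lambda\Big(z+\sum_{l\ge2}c'_l(w_l)\Big)$$
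have a common value $R(z)$. The values to be compared are $t(R(c_1(i)):i\in I)$ and $t(R(c'_1(i)):i\in I)$. They are equal by an identity $t[U_e]\approx t[V_e]$, with $R(0)$ in place of $x$ and $R(\pm1)$ in place of $y$.

In particular, $(\{\Sigma>0\},\{\Sigma'>0\})$ is an equation of $t^{*L}$. Let $\gamma$ be its balance. It remains to choose $L$.

By the law of large numbers there is a $q$ such that, for independent copies $c^{(1)},\dots,c^{(q)}$ of $c$,
$$\kappa=\mathbb E\,\min_{i\in W}\sum_{a=1}^qc^{(a)}(i)>0,$$
and such that the same holds with $-c'$ in place of $c$. Choose an integer $M_0\ge4q/\eta$.

Call $j$ *admissible* for $w$ if $w_{j+1},\dots,w_{j+L}\in W$. If $J\subseteq[0,M_0)$ consists of $q$ admissible integers and $L\ge M_0$, then
$$\sum_{j\in J}\Sigma(T^jw)\ \ge\ \sum_{l=M_0}^{L}\ \min_{i\in W}\sum_{j\in J}c_{l-j}(i)\ -\ qM_0 .$$
The right side does not depend on $w$, and by normality it is $\kappa L+o(L)$. There are only finitely many sets $J$. So, for large $L$, fewer than $q$ admissible integers in $[0,M_0)$ have $\Sigma(T^jw)\le0$. Similarly, fewer than $q$ have $\Sigma'(T^jw)>0$.

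Thus any $M_0$ consecutive integers include at most $2q$ of the kind described in the lemma. For $M\ge M_0$, the interval $[0,M)$ contains at most $4qM/M_0\le\eta M$ of them. $\square$

**THEOREM 3.4** *A variety that satisfies $\Lambda_k$ for some $k$ satisfies $\Lambda_{13000}$.*

**Proof:** We may pass to the idempotent reduct. Let $t$ witness $\Lambda_k$, and apply Lemma 3.3 with $W=I$ and $\eta=1/20$. The average of $\gamma\circ T^j$ over $0\le j<M_0$ is at least $9/10$ at every word. Lemma 3.2, with $b=\gamma$ and $\varepsilon=1/10$, gives
$$5\gamma+\sum_{s\in S}(5\varphi_s\circ s-5\varphi_s)>4 .$$
Put $\psi_s=\lfloor5\varphi_s\rfloor$, so that $|\psi_s|\le1620$. Rounding changes each of the four differences by less than $1$. Hence
$$5\gamma+\sum_{s\in S}(\psi_s\circ s-\psi_s)>0 .\tag{3.3}$$

Choose a finite set of positions containing all those on which these functions depend, and consider the corresponding power of $t$. The function $\gamma$ is a balance of this term. By (3.1), each pair
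$$(\{\psi_s\circ s\ge p\},\{\psi_s\ge p\}),\qquad-1620<p\le1620,$$
is an equation of it. For fixed $s$, the balances of these equations add up to $\psi_s\circ s-\psi_s$. The left side of (3.3) is therefore a sum of $5+4\cdot3240=12965$ balances. $\square$

## 4 Bounding the Number of Matrices

For $u=u(x,y)\in F$, put $u_1=u$ and $u_{k+1}=u(x,u_k)$. This section is devoted to the following exact counterpart of Theorem 3.4.

**THEOREM 4.1** *There is an absolute constant $K$ with the following property. If $\mathcal V$ is an idempotent variety with a Taylor term and $(x,u)\in[1,1]$ in $\mathbf F$, then $\|u_k-x\|\le K$ for some $k$.*

**Proof:** We may assume $u\neq x$. Choose $r$ with $(x,u)\in N_r$. By Lemmas 2.3 and 2.4, there are a term $t$ with variables $I=\{0,\dots,n-1\}$ and a nonempty set $W\subseteq I$ such that:

- $u=t[W]$;
- $1_W$ is a sum of balances of $t$;
- $t$ satisfies the conclusion of Lemma 2.4 for $r$.

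As positions we take $\Gamma$, followed by a copy of $\mathbb Z$, followed by one last position. A word is thus a triple $(w,z,i)\in I^\Gamma\times I^{\mathbb Z}\times I$. Both the action of $\Gamma$ on $w$ and the shift $(\sigma z)_j=z_{j+1}$ come from order automorphisms of the positions.

For a set $Y$ of words with local characteristic function, let $[Y]$ be the value of the function that equals $u$ on $Y$ and $x$ elsewhere. For a local integer function $h$, define
$$\langle h\rangle=\sum_{p\ge1}\big([h\ge p]-[h\le-p]\big)\in\mathbb ZF .$$
All but finitely many summands vanish. Note that $\langle1_Y\rangle=[Y]-x$ and $\langle-h\rangle=-\langle h\rangle$.

In this proof, *bounded* means bounded by an absolute constant, independent of $\mathcal V$, $u$, $t$ and all later choices. Call $h$ **negligible** if both $|h|$ and $\|\langle h\rangle\|$ are bounded. Write $h\sim h'$ if $h-h'$ is negligible. We use four rules, each a bounded number of times.

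(N1) *Sums and differences of negligible functions are negligible.* In fact, $\|\langle h+h'\rangle-\langle h\rangle-\langle h'\rangle\|$ is bounded whenever $h$ and $h'$ are. To see this, apply Lemma 2.2 to a power of $t$. At each variable of that power, the formal sum of $x$'s and $u$'s in question is zero.

(N2) *If $h,h'$ are bounded and $\langle h\rangle=\langle h'\rangle$, then $h\sim h'$.* This follows from the estimate in (N1). By (3.1), it applies when $h'=h\circ g$ for an order automorphism $g$ of the positions.

(N3) *If the functions obtained from $h$ by fixing the letters in a given initial segment of positions are uniformly negligible, then $h$ is negligible.* Apply Lemma 2.2 to the outer factors of the power of $t$, namely those corresponding to that segment.

(N4) *Let $h$ be bounded. Suppose that there is a position where, once the earlier letters are fixed, at most one letter is compatible with $h\ne0$. Then $h$ is negligible.* By (N1) and (N3), we may assume that $h=1_Y$ and that $h$ does not depend on earlier positions. Then $[Y]=t(x,\dots,a,\dots,x)$ for some $a$ in the subalgebra generated by $x$ and $u$. Since $N_r$ is a tolerance, $(x,a)\in N_r$. Thus $\|[Y]-x\|\le2$ by the choice of $t$.

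STEP 1: AN APPROXIMATE SOLUTION. Apply Lemma 3.3 with $\eta=1/(10n)$. Choose $M\ge M_0$ with $L\le\eta M$, and let $Y$ be the set of words with $w_j\in W$ for $-M<j\le0$. Then $[Y]=u_{M+1}$, so it suffices to prove that $1_Y$ is negligible.

The positions defining $Y$ precede those on which $\gamma$ depends. Hence $1_Y\gamma$ is the balance of an equation of a power of $t$, and is negligible by (N2). It remains to prove that
$$b=1_Y(1-\gamma)$$
is negligible. This is a function of $w$ with values in $\{0,1,2\}$.

Fix $w$, and let $j_0$ be the largest integer in $[0,M)$ with $T^{j_0}w\in Y$, if there is one. Then $w_1,\dots,w_{j_0}\in W$. If $0\le j<M$ and $b(T^jw)\ne0$, then either $j_0-L<j\le j_0$, or $j$ is one of the integers counted in Lemma 3.3. The average of $b\circ T^j$ over $[0,M)$ therefore lies between $0$ and $4\eta$. Lemma 3.2, applied to $b/2$, provides local real functions $\varphi_s$ of $w$ with $|\varphi_s|\le648$ and
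$$\Big|\,b-\sum_{s\in S}(\varphi_s-\varphi_s\circ s)\Big|\le\frac1{2n}.\tag{4.1}$$

STEP 2: CUTTING $z$ INTO PIECES. Put $H_0=8n$ and $Q=2H_0^2$. Following Krieger [8], we define markers of $z$. List the blocks of length $2Q+1$ that have no period less than $Q$, and treat them in order. When treating a block, declare $j$ to be a marker if $z_{j-Q}\cdots z_{j+Q}$ equals that block and no previously declared marker is at distance less than $Q$ from $j$.

This rule is local and commutes with $\sigma$. Two occurrences of the same listed block are at least $Q$ apart, so distinct markers are at least $Q$ apart.

Let $E$ be the set of $z$ with no marker at distance less than $Q$ from $0$. If $z\in E$, then $z_{-Q}\cdots z_Q$ has a period less than $Q$. In that case $z_Q$ is determined by the preceding letters: if $p,p'<Q$ are both periods of $z_{-Q}\cdots z_{Q-1}$, then
$$z_{Q-p}=z_{Q-p-p'}=z_{Q-p'}.$$
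By (N4), $b\,1_E$ is negligible.

Assign each integer at distance less than $Q$ from a marker to its nearest marker, choosing the left one in a tie. The integers assigned to a marker form an interval of length at least $Q-1\ge H_0(H_0-1)$. Cut this interval into pieces of lengths $H_0$ and $H_0+1$, by a rule depending only on its length.

Fix $H\in\{H_0,H_0+1\}$. For $0\le l<H$, let $D_l$ be the set of $z$ such that $0$ is the point numbered $l$ in a piece of length $H$. These sets are disjoint, their characteristic functions are local, and $D_l=\sigma^lD_0$. The sets $D_l$ for the two choices of $H$, together with $E$, partition $I^{\mathbb Z}$.

Define functions $e_a$ of $z$, for all integers $a$, by
$$e_0=0,\qquad e_{a+1}-e_a=1_{D_{a\bmod H}}.$$
Then $e_H=\sum_l1_{D_l}$, $e_{a+H}=e_a+e_H$, and $|e_a|\le\lceil|a|/H\rceil$. It is now enough to prove that $b\,e_H$ is negligible.

STEP 3: ROUNDING. We claim that
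$$e_{a+a'}\sim e_a+e_{a'}\quad\text{for all }a,a',\qquad\qquad e_a\sim0\quad\text{if }|a|\le H/n.\tag{4.2}$$

For the first statement we may assume that $0\le a,a'<H$. The function $e_{a+a'}-e_a$ is obtained from $e_{a'}$ by splitting its support into two parts and shifting one by $a$ and the other by $a-H$. Now use (N1) and (N2).

For the second statement, the first allows us to assume $a\ge0$. Let $h(z,i)=e_{ia}(z)$, where $i$ is the letter in the last position. Since $(i+1)a\le H$, we have
$$h\circ\sigma^{-a}-h=(e_{(i+1)a}-e_{ia})-e_a .$$
The left side is negligible by (N2). For fixed $z$, the expression in parentheses is nonzero for at most one $i$, so it is negligible by (N4). This proves (4.2).

Define bounded functions $\psi_s(w,z)=e_{\lfloor H\varphi_s(w)\rfloor}(z)$. For fixed $w$, the first part of (4.2) gives
$$b\,e_H-\sum_{s\in S}(\psi_s-\psi_s\circ s)\ \sim\ e_a,$$
where
$$a=Hb(w)-\sum_{s\in S}\big(\lfloor H\varphi_s(w)\rfloor-\lfloor H\varphi_s(sw)\rfloor\big).$$
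By (4.1), $|a|\le H/(2n)+4\le H/n$, so $e_a$ is negligible. The bounds are uniform in $w$. Hence (N3) gives
$$b\,e_H\sim\sum_{s\in S}(\psi_s-\psi_s\circ s)$$
as functions of the whole word. The right side is negligible by (N1) and (N2). $\square$

## 5 The Mal'cev Conditions

We return to arbitrary varieties and use the following results from [4].

(a) Abelian algebras in a variety with a Taylor term are quasi-affine, that is, subalgebras of reducts of affine algebras (Corollary 4.5).

(b) A variety has a weak difference term if and only if it satisfies an idempotent Mal'cev condition which implies that abelian algebras are affine (Theorem 4.8).

(c) Having a weak difference term and having a difference term are both idempotent Mal'cev conditions (Theorem 4.8 and the remarks after it; see also [5]). Both properties therefore pass to the idempotent reduct of a variety.

The set $J$ in the next proof is the one used in [4, Theorem 4.10].

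**LEMMA 5.1** *Let $\mathbf A$ be an abelian algebra with a term $t$ witnessing $\Lambda_k$. Then $\mathbf A$ is affine. Moreover, if $1_W$ is a sum of balances of $t$, then $\mathbf A$ satisfies $t[W]\approx x$.*

**Proof:** By (a), we may embed $A$ in an abelian group on which $t$ acts as an affine map. Translate so that $0\in A$. Then $t=\sum t_ix_i$ for endomorphisms $t_i$. Each $t_i$ maps $A$ into $A$, so we may assume that $A$ generates the group.

Write $t_U=\sum_{i\in U}t_i$. Then $t_I=1$, and $t_U=t_V$ for every equation $(U,V)$. Thus $\sum h(i)t_i=0$ whenever $h$ is a sum of balances. Taking $h=1_W$ proves the last assertion.

In the rest of the proof, an operation means a member of the clone generated by $\sum t_ix_i$ on the group. Put
$$C=\{c:(1-c)x+cy\text{ is an operation}\},\qquad J=\{c:x+cy-cz\text{ is an operation}\}.$$
The set $C$ contains $1$ and every $t_U$, and is closed under multiplication. The set $J$ contains $0$ and is closed under addition. We also have the following fact.

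> If $p(x,y,z)=(1-c-c')x+cy+c'z$ is an operation and $c+c'\in J$, then $c\in J$. $\quad(5.1)$

Indeed, $p(x,y,z)+(c+c')x-(c+c')z=x+cy-cz$.

We claim that if $c_1,\dots,c_l\in C$ have sum zero, then $c_1\in J$. This is clear for $l=1$, and we use induction on $l$. Let $l\ge2$ and fix $i\in I$. Choose an equation $(U,V)$ with $i\in U\setminus V$, and put $v=t_{U\setminus V}=t_{V\setminus U}$. Substitute into $t$ as follows:

- $(1-c_1)x+c_1y$ in place $i$;
- $(1-c_1)x+c_1z$ in the other places of $U\setminus V$;
- $(1-c_2)x+c_2z$ in the places of $V\setminus U$;
- $x$ in all remaining places.

In the resulting operation, $y$ has coefficient $t_ic_1$, and the coefficients of $y$ and $z$ add up to $v(c_1+c_2)$. In particular, $v(c_1+c_2)\in C$. Since
$$v(c_1+c_2)+vc_3+\dots+vc_l=0,$$
the induction hypothesis gives $v(c_1+c_2)\in J$. By (5.1), $t_ic_1\in J$. Summing over $i$ proves the claim.

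The condition $\Lambda_k$ gives $\sum h(i)t_i=0$, where all $h(i)$ are positive integers. Therefore $1+\sum(h(i)-1)t_i=0$, and the claim yields $1\in J$. Thus $\mathbf A$ has a Mal'cev term, and an abelian algebra with a Mal'cev term is affine [2]. $\square$

By a **linear system** we mean a finite set of identities, each side of which contains at most one operation symbol, together with the idempotent law for every symbol. A **convex solution** interprets each symbol as an operation $\sum p_ix_i$ on $\mathbb R$, with $p_i\ge0$ and $\sum p_i=1$, so that the identities hold.

**THEOREM 5.2** *The following are equivalent for any variety $\mathcal V$.*

(1) *$\mathcal V$ has a weak difference term.*

(2) *$\mathcal V$ has terms satisfying some linear system that has no convex solution.*

(3) *$\mathcal V$ satisfies $\Lambda_k$ for some $k$.*

(4) *$\mathcal V$ satisfies $\Lambda_{13000}$.*

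*In particular, having a weak difference term is a strong Mal'cev condition.*

**Proof:** Assume (1), and pass to the idempotent reduct using (c). If $d$ is a weak difference term, then $(x,d(x,y,y))$ and $(x,d(y,y,x))$ belong to $[1,1]$ in $\mathbf F$. Applying Lemma 2.3 twice gives a refinement of $d$ in which both $1_{\{2,3\}}$ and $1_{\{1,2\}}$ are sums of balances. Their sum is strictly positive, so (3) holds.

Theorem 3.4 gives (3)$\Rightarrow$(4). Lemma 5.1 and (b) give (4)$\Rightarrow$(1).

If $\sum p_ix_i$ were a convex solution of the identities in $\Lambda_k$, every balance would have mean zero with respect to $p$. This is impossible when a sum of balances is strictly positive. Hence (3)$\Rightarrow$(2).

Assume (2), and let $t$ be the $*$-product of the terms in question. Each side of each identity of the system is obtained from $t$ by substituting variables. For each identity and each variable in it, set that variable equal to $y$ and the others equal to $x$. This gives finitely many equations of $t$.

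Suppose that all their balances had mean zero with respect to some probability vector $p$. Identifying variables in $\sum p_ix_i$ would then give a convex solution of the system. So there is no such $p$. By Gordan's theorem of the alternative, some rational linear combination of these balances is strictly positive. We may clear denominators, and the negative of a balance is a balance. Thus (3) holds. $\square$

**THEOREM 5.3** *There is an absolute constant $k_1$ such that a variety has a difference term if and only if it satisfies $\Lambda^*_{k_1}$. In particular, having a difference term is a strong Mal'cev condition.*

**Proof:** Put $k_1=2K+1$, with $K$ as in Theorem 4.1. Suppose that the variety has a difference term. By (c), its idempotent reduct has a difference term $d$, and by Theorem 5.2 it has a Taylor term. Put $u=d(x,y,y)$, so that $(x,u)\in[1,1]$ in $\mathbf F$. Define
$$d_1=d,\qquad d_{k+1}(x,y,z)=d\big(x,\,d_k(x,y,y),\,d_k(x,y,z)\big).$$
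By induction, $d_k(x,x,y)=y$ and $d_k(x,y,y)=u_k$. Theorem 4.1 gives a $k$ with $\|d_k(x,y,y)-x\|\le K$. Lemma 2.3, applied to $d_k$ with $W=\{2,3\}$, now yields $\Lambda^*_{k_1}$ with $Z=\{3\}$.

Conversely, let $t$, $Z$, $W$ witness $\Lambda^*_k$. The pair $(I,Z)$ is an equation of $t$. Adding its balance to $1_W$ gives $1+1_{W\setminus Z}$, so $t$ witnesses $\Lambda_{k+1}$.

Define $d(x,y,z)$ by putting $z$ in the places from $Z$, $y$ in the places from $W\setminus Z$, and $x$ elsewhere. Then $d(x,x,y)\approx y$ and $d(x,y,y)=t[W]$.

Let $\theta$ be a congruence of an algebra in the variety. Each block of $\theta/[\theta,\theta]$ is an abelian algebra under $t$, and by Lemma 5.1 it satisfies $t[W]\approx x$. Hence $d(a,b,b)\;[\theta,\theta]\;a$ whenever $(a,b)\in\theta$. $\square$

Kearnes and Szendrei proved that an idempotent Mal'cev condition which fails in semilattices makes abelian algebras affine [4, Theorem 4.10]. For linear systems we now have an exact criterion.

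**COROLLARY 5.4** *A linear system implies the existence of a weak difference term if and only if it has no convex solution. This can be decided in polynomial time.*

**Proof:** One direction is part of Theorem 5.2. For the other, the real line with all convex combinations is abelian and not affine [4, Example 4.13], so its variety has no weak difference term. The existence of a convex solution is a linear feasibility problem in the coefficients. $\square$

**COROLLARY 5.5** *The condition $\Lambda_{13000}$ forces abelian algebras to be affine, and it is implied by every idempotent Mal'cev condition that does so. Moreover, the congruence equation of [4, Theorem 4.8 (2)] holds with one fixed value of its parameter in all varieties with a weak difference term.*

**Proof:** The first statement follows from (b) and Theorem 5.2. For the second, the variety presented by $\Lambda_{13000}$ has a weak difference term, so it satisfies the congruence equation for some value of the parameter. This variety is interpretable in every variety with a weak difference term, and congruence equations pass along interpretations. $\square$

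## 6 Related Remarks

We have made no attempt to minimize the number $13000$, and we have not computed $k_1$. The number of identities in Theorem 5.2 cannot be lowered to $2$. For a witness of $\Lambda_2$ we must have $V_e\subseteq U_e$, and the two sets $U_e\setminus V_e$ must cover the variables. In the two-element majority algebra all term operations are monotone and self-dual. One of these two sets therefore satisfies $t[U_e\setminus V_e]\approx y$, and this forces $t[U_e]\approx y$ and $t[V_e]\approx x$. It would be interesting to know whether $\Lambda_3$ suffices.

Theorem 4.1 also bears on congruence meet semidistributivity, which is equivalent to congruence neutrality [4, Corollary 4.7]. In the idempotent reduct of a neutral variety we may take $u=y$. Lemma 2.3 then expresses the constant function $1$ as a sum of $2K+1$ balances. Conversely, by Lemma 5.1, such an expression makes all abelian congruences trivial. This is again a strong Mal'cev condition. The preprint [12] asserts that no strong condition characterizes this class, and so is incompatible with Theorem 4.1. We have not examined its proof. Theorem 5.2 and Corollaries 5.4 and 5.5 do not use Section 4.
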